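\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The hyperbolic Schr\"odinger equation on $\R\times\T$]{Global well-posedness of the cubic hyperbolic Schr\"odinger equation on $\R\times\T$ for large data in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic hyperbolic Schr\"odinger equation on $\R\times\T$ is globally well-posed for all data in the critical space $L^2$, for either sign of the nonlinearity. This answers a question of Deng, Fan and Zhao, who treated small data. An inverse Strichartz inequality on the cylinder reduces the problem to a spacetime bound on the plane. We prove that bound by combining a div-curl estimate in the null directions with a unique continuation argument.
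\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
i\pa_tu+(\pa_{x_1}^2-\pa_{x_2}^2)u=\mu|u|^2u,\qquad u|_{t=0}=u_0,\qquad (x_1,x_2)\in\R\times\T,
\end{equation}
where $\mu=\pm1$ and $\T=\R/2\pi\Z$. The equation describes the envelope of a train of gravity waves on deep water. It conserves the mass $\|u(t)\|_{L^2}^2$. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the mass, so $L^2$ is the critical space and the value of the period is immaterial. The energy is conserved too, but its quadratic part is indefinite. Thus neither sign of $\mu$ is defocusing.

On $\R^2$, Ghidaglia and Saut \cite{GS1,GS2} developed the local theory and excluded localized travelling waves. Totz \cite{To} proposed an approach to global existence for regular data. Dodson, Marzuola, Pausader and Spirn \cite{DMPS} proved a profile decomposition and recorded the conjecture that all $L^2$ solutions scatter. We refer to \cite{SW} for a survey.

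On $\R\times\T$, Ba\c{s}ako\u{g}lu, Sun, Tzvetkov and Wang \cite{BSTW} proved local well-posedness of \eqref{eq} in $H^s$ for $s>0$. Deng, Fan and Zhao \cite{DFZ} removed the loss from the $L^4$ Strichartz estimate, as Takaoka and Tzvetkov \cite{TT} had done in the elliptic case. They deduced global well-posedness for small $L^2$ data and raised the large data problem.

We solve this problem here. For elliptic equations, results of this kind are obtained by transferring a known Euclidean theorem, as in Ionescu--Pausader \cite{IP} and Herr--Kwak \cite{HK}. We use the scheme of \cite{IP}, but the Euclidean theorem has to be proved as well. The main obstacle in both steps is the noncompact group of Lorentz boosts. On the cylinder, a concentrating wave can be a thin strip that winds around many times. On the plane, a minimal blowup solution can contract in one null direction while it expands in the other, and our monotonicity formula does not exclude this.

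\begin{theorem}\label{main}
Let $\mu=\pm1$ and $\|u_0\|_{L^2(\R\times\T)}^2\le M$. Then \eqref{eq} has a unique global solution $u\in C(\R;L^2)\cap L^4_{\rm loc}(\R;L^4)$. For every bounded interval $I$,
\begin{equation}\label{mainbd}
\int_I\int_{\R\times\T}|u|^4\le C(M)(1+|I|),
\end{equation}
and the map $u_0\mapsto u\in C(I;L^2)$ is Lipschitz on bounded sets. If $u_0\in H^k$ with $k\in\Z_+$, then $\|u(t)\|_{H^k}\le Ce^{C|t|}\|u_0\|_{H^k}$ with $C=C(k,M)$.
\end{theorem}

For $\mu=-1$, the line soliton $\sqrt2e^{it}\operatorname{sech}x_1$ shows that the growth in \eqref{mainbd} is optimal. The theorem implies that no transversely periodic $L^2$ perturbation of this soliton collapses in finite time.

\subsection{The equation in null coordinates}
Put $x=(x_1+x_2)/2$, $y=(x_1-x_2)/2$ and $z=(x,y)$. Then \eqref{eq} becomes
\begin{equation}\label{null}
\cH u:=(i\pa_t+\pa_x\pa_y)u=F(u):=\mu|u|^2u
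\end{equation}
on $\cC=\R^2/\Z\omega$, where $\omega=(\pi,-\pi)$. We identify functions on $\cC$ with periodic functions on $\R^2$. Their frequencies lie in $\Gamma=\{(\xi,\eta):\xi-\eta\in2\Z\}$. We write $D=-i\pa$ and $U(t)=e^{it\pa_x\pa_y}$, and $Uf$ denotes the free solution with data $f$.

On $\R^2$, equation \eqref{null} is invariant under the group of maps
\begin{equation}\label{sym}
gv=\frac{e^{i(\theta+\xi_0x+\eta_0y-t\xi_0\eta_0)}}{\sqrt{ab}}\,
v\Big(\frac{t-t_0}{ab},\frac{x-x_0-(t-t_0)\eta_0}{a},\frac{y-y_0-(t-t_0)\xi_0}{b}\Big),
\end{equation}
where $a,b>0$. Each $g$ preserves the mass and the $L^4_{t,z}$ norm. Also $\cH g=(ab)^{-1}g\cH$, and $(ab)^{-1}g$ preserves the $L^{4/3}_{t,z}$ norm.

\begin{definition}
A \emph{frame} is a sequence $g_n$ of maps \eqref{sym} whose parameters satisfy $(\xi_n,\eta_n)\in\Gamma$, $a_nb_n\to0$, $t_n\to0$ and $-t_n/(a_nb_n)\to s_*\in[-\infty,\infty]$.
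\end{definition}

The map $g_n^{-1}$ turns functions on $\cC$ into functions with period $\omega_n=(\pi/a_n,-\pi/b_n)$. Its length $\ell_n=|\omega_n|\ge(a_nb_n)^{-1/2}$ tends to infinity. We transplant a function $v$ on $\R\times\R^2$ to the cylinder by
\[
g_n^\sharp v(t,z)=\sum_{j\in\Z}g_n\big(1_{\{|z|<\ell_n/2\}}v\big)(t,z+j\omega).
\]
The summands have disjoint supports, so $F(g_n^\sharp v)=(a_nb_n)^{-1}g_n^\sharp F(v)$.

\subsection{Outline of the proof}
The theorem rests on two propositions. The first gives the spacetime bound behind the scattering conjecture in \cite{DMPS}.

\begin{proposition}[Bound on the plane]\label{plane}
Every solution of \eqref{null} on $\R^2$ with mass at most $M$ is global and satisfies $\|u\|_{L^4(\R\times\R^2)}\le C(M)$.
\end{proposition}

The second says that, over short times, every concentration on the cylinder is planar.

\begin{proposition}[Profiles on the cylinder]\label{prof}
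Let $\tau_n\to0$ and $\|f_n\|_{L^2(\cC)}^2\le M$. Along a subsequence there are at most countably many frames $g_n^j$ and functions $\varphi^j\in L^2(\R^2)$, with $\sum\|\varphi^j\|_2^2\le M$, such that the following hold on $[0,\tau_n]\times\cC$.
\begin{enumerate}
\item The remainder $r_n^J=Uf_n-\sum_{j\le J}(g_n^j)^\sharp U\varphi^j$ satisfies $\lim_J\limsup_n\|r_n^J\|_{L^4}=0$.
\item If $j\ne k$ and $v,v'\in L^4(\R^3)$, then $\|(g_n^j)^\sharp v\cdot(g_n^k)^\sharp v'\|_{L^2}\to0$.
\item For every frame and every $h\in L^{4/3}(\R^3)$,
\[
\Big\|\int_0^tU(t-t')(a_nb_n)^{-1}g_n^\sharp h(t')\,dt'-g_n^\sharp\int_{s_*}^sU(s-s')h(s')\,ds'\Big\|_{L^4}\to0 .
\]
\end{enumerate}
\end{proposition}

Sections \ref{s3} and \ref{s4} contain their proofs. We first deduce the theorem, using the local theory recalled in Section \ref{s2}.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(a) A bound on short intervals.} We claim that for some $n=n(M)$, every solution of mass at most $M$ on a compact interval of length at most $1/n$ has $L^4$ norm at most $n$. Otherwise there are such solutions $u_n$ on $[0,\tau_n]$, with $\tau_n\to0$, whose $L^4$ norms tend to infinity. Apply Proposition \ref{prof} to $f_n=u_n(0)$, and let $v^j$ solve
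\[
v^j(s)=U(s)\varphi^j-i\int_{s_*^j}^sU(s-s')F(v^j(s'))\,ds'
\]
on the plane. It exists near $s_*^j$ by the local theory. By Proposition \ref{plane} and the small data theory, it is global and $\|v^j\|_{L^4}\lesssim_M\|\varphi^j\|_2$. Set $V_n^j=(g_n^j)^\sharp v^j$ and
\[
\tilde u_n=Uf_n-i\int_0^tU(t-t')\sum_{j\le J}F(V_n^j(t'))\,dt'.
\]
By (3), $\tilde u_n=\sum_{j\le J}V_n^j+r_n^J+o(1)$ in $L^4$. By (2),
\[
\limsup_n\Big\|\sum_{j\le J}V_n^j\Big\|_{L^4}^4\le\sum_j\|v^j\|_{L^4}^4\lesssim_M1,\qquad
\Big\|F\Big(\sum_{j\le J}V_n^j\Big)-\sum_{j\le J}F(V_n^j)\Big\|_{L^{4/3}}\to0 .
\]
By (1), if $J$ and then $n$ are large, we have $\|\tilde u_n\|_{L^4}\lesssim_M1$, and $\cH\tilde u_n-F(\tilde u_n)$ is as small as we wish in $L^{4/3}$. Since $\tilde u_n(0)=u_n(0)$, stability bounds $\|u_n\|_{L^4}$, a contradiction.

\textbf{(b) Conclusion.} The claim, mass conservation and the blowup criterion give global existence and \eqref{mainbd}. Now split $I$ into $O_{M,k}(1+|I|)$ intervals on which the $L^4$ norm is small. On each, apply \eqref{str} to the difference of two solutions, or to derivatives of $u$ together with $\|F(u)\|_{W^{k,4/3}}\lesssim\|u\|_{L^4}^2\|u\|_{W^{k,4}}$. This gives the remaining assertions.
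\end{proof}

\section{Preliminaries}\label{s2}

\subsection{Linear estimates}
For $t_0\in I$ we have the Strichartz estimate
\begin{equation}\label{str}
\|w\|_{L^\infty_tL^2_z\cap L^4_{t,z}(I)}\lesssim\|w(t_0)\|_2+\|\cH w\|_{L^{4/3}_{t,z}(I)}.
\end{equation}
It holds on $\R^2$ for every $I$ \cite{GS1}, and on $\cC$ for $|I|\le1$ \cite[Theorem 1.1 and Section 3]{DFZ}. We use its standard consequences in both settings. The problem is locally well-posed in $L^2$, and a solution continues as long as its $L^4$ norm is finite. Schwartz data on the plane give Schwartz solutions. Finally there is \emph{stability}: if $\|\tilde u\|_{L^4(I)}\le A$ and
\[
e=\|u(t_0)-\tilde u(t_0)\|_2+\|\cH\tilde u-F(\tilde u)\|_{L^{4/3}(I)}
\]
is small in terms of $A$, then the solution $u$ exists on $I$ and $\|u-\tilde u\|_{L^\infty L^2\cap L^4}\lesssim_Ae$.

\begin{lemma}\label{rellich}
The functions on $[0,T]\times\R^2$ with $\|w(0)\|_2+\|\cH w\|_{L^{4/3}}\le1$ form a precompact subset of $L^2([0,T];L^2_{\rm loc})$.
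\end{lemma}

\begin{proof}
Plancherel's theorem gives $\||D_y|^{1/2}Uf\|_{L^\infty_xL^2_{t,y}}\lesssim\|f\|_2$, and the same with $x$ and $y$ exchanged. By the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, the set is bounded in $L^2H^{1/2}_{\rm loc}$. The time derivatives are bounded in $L^{4/3}H^{-2}$, so the Aubin--Lions lemma applies.
\end{proof}

If $\hat f\in C_c^\infty(\R^2)$, stationary phase shows that $v=Uf$ satisfies $|v|\lesssim\langle t\rangle^{-1}\langle z/\langle t\rangle\rangle^{-10}$. Let $\omega'$ be a vector of length $\ell\ge1$, and let $\sigma$ be the component of $z$ normal to $\omega'$. Summing the last bound gives
\begin{equation}\label{per}
\sum_{j\in\Z}|v(t,z+j\omega')|\lesssim\big(\langle t\rangle^{-1}+\ell^{-1}\big)\langle\sigma/\langle t\rangle\rangle^{-5}.
\end{equation}

\subsection{Bilinear estimates}
We quote two estimates on $\R^2$. Suppose that $\hat f,\hat f'$ are supported in axis-parallel rectangles with sides $O(1)$, on which $|\xi-\xi'|\sim|\eta-\eta'|\sim1$. Lee \cite{Lee} and Vargas \cite{Va} proved that
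\begin{equation}\label{LV}
\|Uf\cdot Uf'\|_{L^p(\R^3)}\lesssim\|f\|_2\|f'\|_2,\qquad p>5/3 .
\end{equation}
The embedding $L^2\subset X_3$ of \cite[Section 4.1]{DMPS} and H\"older's inequality give
\begin{equation}\label{Xp}
\sum_R\Big(|R|^{-1/2}\int_R|h|\Big)^3\lesssim\|h\|_2^3,
\end{equation}
where $R$ runs over all products of two dyadic intervals.

Next let $u$ solve \eqref{null} on the plane. Let $\hat u(t,x,\eta)$ be its unitary Fourier transform in $y$ alone, and put $\nu=|\hat u|^2$. For Schwartz solutions,
\begin{equation}\label{tr}
\pa_t\nu+\eta\,\pa_x\nu=\mathcal N:=2\operatorname{Im}\big(\overline{\hat u}\,\widehat{F(u)}\big).
\end{equation}
We shall apply the div-curl identity to pairs of these balance laws. The identity is that of Zhou \cite{Zh}. Zhang and Zhou \cite[Section 2.3]{ZZ} apply it to the mass and momentum laws of the hyperbolic Schr\"odinger operator. Related interaction functionals appear in \cite{CKSTT,PV,IT}. In a null direction the source term can be estimated at each fixed $(t,x)$.

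\begin{lemma}\label{flux}
Fix $(t,x)$, and let $0<\delta<1$ and $\varpi(p)=\min(p^2,|p|)$. Then
\[
\Big|\int G(\eta)\mathcal N\,d\eta\Big|\lesssim\delta\|G\|_{C^2}\iint\varpi(\eta-\eta')\big(1+\delta^{-2}1_{\{|\eta|,|\eta'|>\delta\}}\big)\nu(\eta)\nu(\eta')\,d\eta\,d\eta'.
\]
\end{lemma}

\begin{proof}
After symmetrization, the integral on the left is a constant multiple of
\[
\iiint\big[G(\eta)-G(\eta+p)-G(\eta+q)+G(\eta+p+q)\big]
\operatorname{Im}\big[\overline{\hat u(\eta)}\hat u(\eta+p)\hat u(\eta+q)\overline{\hat u(\eta+p+q)}\big].
\]
By symmetry we may restrict to $|q|\le|p|$. There the first bracket is $O(\|G\|_{C^2}\min(p^2,1))$.

For fixed $p$, write $f(\eta)=|\hat u(\eta)\hat u(\eta+p)|=f_0+f_1$, where $f_1$ is the part on which $|\eta|,|\eta+p|>\delta$. The support of $f_0$ has measure at most $4\delta$. Hence
\begin{align*}
\iint_{|q|\le|p|}f(\eta)f(\eta+q)\,d\eta\,dq&\le4\delta\|f_0\|_2^2+4|p|\|f_0\|_2\|f_1\|_2+2|p|\|f_1\|_2^2\\
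&\lesssim\delta(1+|p|)\big(\|f\|_2^2+\delta^{-2}\|f_1\|_2^2\big).
\end{align*}
Multiply by $\min(p^2,1)$ and integrate in $p$.
\end{proof}

For real $\alpha,\beta,c$, consider the operator
\begin{equation}\label{Z}
Z=\kappa(t)D_y+\beta x-c,\qquad\kappa(t)=\alpha-\beta t.
\end{equation}
It commutes with $\cH$, and $e^{i\theta Z}$ is one of the symmetries \eqref{sym}. It multiplies $\hat u$ by $\zeta=\kappa(t)\eta+\beta x-c$, and $(\pa_t+\eta\pa_x)\zeta=0$. Define
\[
E(t)=\iint\min(|\zeta|,1)\nu\,dx\,d\eta,\qquad E_*(t)=\inf_{c'\in\R}\iint\min(|\zeta-c'|,1)\nu\,dx\,d\eta .
\]

\begin{proposition}[Div-curl estimate]\label{dc}
Let $u$ be a solution on $[t',t'']\times\R^2$ with mass at most $M$, and let $0<\delta\le\delta_0(M)$. Suppose that on this interval $\kappa$ does not change sign and $E\le\delta^5$. Then, with constants depending only on $M$,
\begin{gather}
\int_{t'}^{t''}\!\!\iiint|\eta-\eta'|\min(|\kappa||\eta-\eta'|,1)\,\nu(t,x,\eta)\nu(t,x,\eta')\,d\eta\,d\eta'dx\,dt\lesssim E_*(t')+E_*(t''),\label{dc1}\\
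\Big|\Big[\iint G(\zeta)\nu\,dx\,d\eta\Big]_{t'}^{t''}\Big|\lesssim\delta\|G\|_{C^2}\big(E_*(t')+E_*(t'')\big).\label{dc2}
\end{gather}
\end{proposition}

\begin{proof}
By stability and Fatou's lemma, it suffices to treat Schwartz solutions with $E\le2\delta^5$. The case $\kappa\equiv0$ is trivial. Replacing $Z$ by $-Z$ if necessary, we assume $\kappa>0$ on $(t',t'')$. Choose a smooth cutoff $0\le\psi\le1$ at scale $\delta$ that vanishes for $|\zeta|\le\delta/2$ and equals $1$ for $|\zeta|\ge\delta$. Then $\iint\psi(\zeta)\nu\le4\delta^4$. Let primes denote evaluation at $(t,x',\eta')$, and set
\[
H(\zeta,\zeta')=\big(1+\delta^{-2}\psi(\zeta)\psi(\zeta')\big)\arctan(\zeta-\zeta'),\qquad
\mathcal M(t)=\int_{\R^4}\operatorname{sgn}(x-x')H(\zeta,\zeta')\nu\nu'.
\]
Since $|\arctan(\zeta-\zeta')|\lesssim\min(|\zeta-c'|,1)+\min(|\zeta'-c'|,1)$, we have $|\mathcal M|\lesssim_ME_*$. From \eqref{tr} we obtain the div-curl identity
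\[
\frac{d\mathcal M}{dt}=2\iiint(\eta-\eta')H\nu\nu'\big|_{x'=x}\,d\eta\,d\eta'dx+2\iint G_{t,x}(\zeta)\mathcal N\,d\eta\,dx,
\]
where $G_{t,x}(\cdot)=\iint\operatorname{sgn}(x-x')H(\cdot,\zeta')\nu'\,dx'd\eta'$. Note that $\|G_{t,x}\|_{C^2}\lesssim M+\delta^{-4}\delta^4$. The first term is at least
\[
\mathcal B(t)=\iiint\kappa^{-1}\varpi(\zeta-\zeta')\big(1+\delta^{-2}1_{\{|\zeta|,|\zeta'|>\delta\}}\big)\nu\nu'\big|_{x'=x}\,d\eta\,d\eta'dx.
\]
The inequality in Lemma \ref{flux} holds for any function of $\eta$, so we may apply it in the variable $\zeta$. This gives
\[
\int\Big|\int G(\zeta)\mathcal N\,d\eta\Big|dx\lesssim\delta\sup_x\|G\|_{C^2}\,\mathcal B(t),
\]
where $G$ may depend on $(t,x)$. For $\delta\le\delta_0(M)$ we conclude that $d\mathcal M/dt\ge\mathcal B/2$. Hence $\int\mathcal B\,dt\lesssim E_*(t')+E_*(t'')$, which implies \eqref{dc1}. The last display and \eqref{tr} then give \eqref{dc2}.
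\end{proof}

We also record the virial identities. For a Schwartz solution and a $C^4$ weight $\Psi$ whose derivatives grow polynomially, $I(t)=\int\Psi|u|^2$ satisfies
\begin{equation}\label{vir}
\begin{aligned}
I'&=\int\operatorname{Im}\big(\bar u(\Psi_xu_y+\Psi_yu_x)\big),\\
I''&=\int\Psi_{xx}|u_y|^2+2\Psi_{xy}\operatorname{Re}(u_x\bar u_y)+\Psi_{yy}|u_x|^2-\Psi_{xxyy}|u|^2+\mu\Psi_{xy}|u|^4 .
\end{aligned}
\end{equation}

\subsection{Taylor expansions}
The following lemma is a form of the method of majorants.

\begin{lemma}\label{taylor}
Let $X,Y$ be real Banach spaces and let $\Phi(w)=\Phi_1w+\Phi_2(w,w)+\Phi_3(w,w,w)$ map $X$ to $Y$. Assume that the multilinear maps $\Phi_i$ have norms at most $A$ and that $\|w\|\le A\|\Phi_1w\|$. Suppose that $w(\theta)\to0$ as $\theta\to0$, and that $\Phi(w(\theta))$ has an asymptotic expansion $\sum_{n\ge1}f_n\theta^n$. Then $w(\theta)$ has an asymptotic expansion $\sum_{n\ge1}w_n\theta^n$. If $\|f_j\|\le B^j$ for $1\le j\le n$, then $\|w_n\|\le(CB)^n$ with $C=C(A)$.
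\end{lemma}

\begin{proof}
For small $\theta$ we have $\|w(\theta)\|\lesssim\|\Phi(w(\theta))\|=O(\theta)$. Suppose that $w(\theta)=\sum_{j<n}w_j\theta^j+\theta^n\rho(\theta)$ with $\rho$ bounded. Substitution gives $\Phi_1\rho(\theta)=y_n+O(\theta)$, where
\[
y_n=f_n-\sum_{i+j=n}\Phi_2(w_i,w_j)-\sum_{i+j+l=n}\Phi_3(w_i,w_j,w_l)
\]
and all indices are positive. Negative powers of $\theta$ cannot occur, because $\rho$ is bounded. The range of $\Phi_1$ is closed, so $y_n=\Phi_1w_n$ for some $w_n$, and $\rho=w_n+O(\theta)$. This proves the expansion.

By induction, $\|w_j\|\le W_jB^j$ for $j\le n$, where $W=\sum_{j\ge1}W_j\theta^j$ solves $W=A\theta/(1-\theta)+A^2(W^2+W^3)$. The implicit function theorem shows that $W$ is analytic near $0$, so $W_n\le C^n$.
\end{proof}

\section{Estimates on the plane}\label{s3}

Suppose that Proposition \ref{plane} fails. We use the reduction in \cite[Section 5]{DMPS}, which follows from the profile decomposition proved there by the argument of \cite{TVZ}. It provides a maximal solution $u$ on $(T_-,T_+)$ and a compact set $\mathcal K\subset L^2(\R^2)$ with two properties:
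\begin{itemize}
\item the $L^4$ norm of $u$ is infinite near both $T_-$ and $T_+$;
\item for each $t$ there is a symmetry $g$, with time parameter $t$, such that $(g^{-1}u)(0)\in\mathcal K$.
\end{itemize}
We take $\mathcal K$ to be the closure of these points. By stability, each element of $\mathcal K$ is then the initial value of a solution with the same two properties. Constants in this section may depend on $u$.

\subsection{The two scales}
Split the lifespan into intervals $J_k=[t_k,t_{k+1}]$, $k\in\Z$, with $\|u\|_{L^4(J_k)}=1$. Let $g_k$ be the symmetry at time $t_k$, with parameters $a_k,b_k,x_k,y_k,\xi_k,\eta_k$. The \emph{$k$-th coordinates} are those obtained by applying $g_k^{-1}$.

By compactness of $\mathcal K$ and stability, the functions $g_k^{-1}(1_{J_k}u)$ are precompact in $L^4$, and their time slices are precompact in $L^2$. For the same reason the maps $g_k^{-1}g_{k+1}$ lie in a compact subset of the group. In particular,
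\begin{equation}\label{local}
|J_k|\sim a_kb_k,\quad b_{k+1}\sim b_k,\quad|\eta_{k+1}-\eta_k|\lesssim b_k^{-1},\quad\big|x_{k+1}-x_k-|J_k|\eta_k\big|\lesssim a_k,
\end{equation}
and similarly with $x$ and $y$ exchanged.

\begin{lemma}\label{sum}
For $j\le l$ we have $\sum_{k=j}^lb_k^{-1}\lesssim b_j^{-1}+b_l^{-1}$. The same holds for $a_k$.
\end{lemma}

\begin{proof}
Let $N=A\sum_{k=j}^lb_k^{-1}$ and $Z=(D_y-\eta_j)/N$. By \eqref{local}, $|\eta_k-\eta_j|\lesssim N/A$ for $j\le k\le l$. By compactness, $E\le\delta_0^5$ on $[t_j,t_{l+1}]$ if $A$ is a large fixed constant. Since $N\ge b_k^{-1}$, the contribution of $J_k$ to the left side of \eqref{dc1} is at least
\[
\frac1{b_kN}\int_{J_k}\iiint|\eta-\eta'|\min(b_k|\eta-\eta'|,1)\,\nu(t,x,\eta)\nu(t,x,\eta').
\]
In the $k$-th coordinates this integral becomes the same expression with $b_k=1$. That expression is lower semicontinuous and positive on nonzero solutions, so it is $\gtrsim1$ by compactness. Thus $E_*(t_j)+E_*(t_{l+1})\gtrsim1/A$. But compactness makes this sum tend to zero as $(b_j^{-1}+b_l^{-1})/N\to0$.
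\end{proof}

Call a positive sequence $c_k$ \emph{contracting} if $c_k\lesssim\gamma^{k-j}c_j$ for $k\ge j$ and some $\gamma<1$. Call it \emph{expanding} if $1/c_k$ is contracting. If $\liminf_{k\to\infty}b_k^{-1}=0$, the lemma gives $\sum_{k\ge j}b_k^{-1}\lesssim b_j^{-1}$, so $b_k$ is expanding. Otherwise it gives $\sum_{k=0}^lb_k^{-1}\lesssim b_l^{-1}$, so $b_k$ is contracting on $k\ge0$. The same alternative holds for $a_k$.

We now select a better solution by rescaling, as in \cite{KTV}. Let $k_m$ maximize $|J_k|$ over $m\le k\le3m$. On at least one side of $k_m$, the next $m$ intervals are no longer than $J_{k_m}$. Along a subsequence, $(g_{k_m}^{-1}u)(0)$ converges, and so does $g_{k_m}^{-1}g_{k_m+k}$ for each $k$. We replace $u$ and the $g_k$ by these limits. Then $t_0=0$ and $a_0=b_0=1$, each of the two sequences $a_k,b_k$ is contracting or expanding on all of $\Z$, and
\begin{equation}\label{short}
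\min(t_m,|t_{-m}|)\lesssim m\qquad(m\ge1).
\end{equation}
Below, $\gamma<1$ may be increased finitely many times.

\subsection{Analyticity}
We shall show that $u$ is analytic along several groups of symmetries. The principle that the low modes determine a compact solution, and pass their regularity to it, goes back to Hale and Raugel \cite{HR}. Put
\[
\|w\|_k=\|w(t_k)\|_2+\|\cH w\|_{L^{4/3}(J_k)},\qquad\Lambda w=\cH w-\mu(2|u|^2w+u^2\bar w),\qquad L=xD_x-yD_y.
\]

\begin{lemma}\label{cpt}
Suppose that, in the $k$-th coordinates, $Z$ equals $L$ or has the form \eqref{Z} with bounded coefficients, possibly with $x$ and $y$ exchanged. For each $\eps>0$ there is $K$, independent of $k$ and $Z$, such that
\[
\||u|^2w\|_{L^{4/3}(J_k)}\le\eps\|w\|_k+K\|1_{\{|Z|\le K\}}w\|_{L^\infty L^2(J_k)}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(u_m,Z_m,w_m)$ with $K=m$, written in the corresponding coordinates, with $w_m$ of norm one. Then $\|1_{\{|Z_m|\le m\}}w_m\|_{L^\infty L^2}\lesssim1/m$. For Schwartz $\phi$ we also have $\|1_{\{|Z_m|>m\}}\phi\|_2\le\|Z_m\phi\|_2/m\to0$. So $w_m\rightharpoonup0$, and Lemma \ref{rellich} gives $w_m\to0$ in $L^2_{\rm loc}$.

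Along a subsequence, $|u_m|^2$ converges in $L^2_{t,z}$. Approximating its limit by bounded functions of compact support, and using the $L^4$ bound on $w_m$, we get $|u_m|^2w_m\to0$ in $L^{4/3}$. This is a contradiction.
\end{proof}

\begin{lemma}\label{an}
Let $Z=\kappa(t)D_y+\beta x$, where $\kappa=\alpha-\beta t$ does not change sign on $[t_j,T_+)$. Suppose that
\[
|\kappa(t_k)|b_k^{-1}+|\beta|a_k\lesssim\gamma^{k-j}\qquad(k\ge j).
\]
Then $c_k=\kappa(t_k)\eta_k+\beta x_k$ has a limit $c$ as $k\to\infty$, and $\|(Z-c)^nu(t)\|_2\le(Cn)^n$ for $t\in J_j$ and $n\ge1$. The constant is independent of $j$. The same holds with time reversed, or with $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
Take $j=0$. By \eqref{local}, $|c_{k+1}-c_k|\lesssim\gamma^k$, so $c$ exists. Replace $Z$ by $Z-c$. In the $k$-th coordinates, $Z$ then has the form \eqref{Z} with coefficients $O(\gamma^k)$.

\emph{Step 1: H\"older continuity.} Fix $t\in J_k$ and let $\Theta(N)=\iint\min(|\zeta|,N)\nu(t)$. If $N\ge A\gamma^k$ with $A=A(\delta)$ large, Proposition \ref{dc} applies to $Z/N$ on every interval $[t,t'']$. Moreover $E(t'')\to0$ as $t''\to T_+$. Taking $G(\zeta)=\zeta^2/(1+\zeta^2)$ in \eqref{dc2}, we find for almost every such $N$ that
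\[
\Theta'(N)=\iint_{|\zeta|>N}\nu(t)\le C\delta\,\frac{\Theta(N)}N .
\]
Fix $\delta$ with $C\delta\le1/2$. Since $\Theta(N)\lesssim N$, integration gives $\Theta(N)\lesssim(\gamma^kN)^{1/2}$ for all $N>0$. Let $w(\theta)=e^{i\theta Z}u-u$. Then $\|w(\theta)(t)\|_2^2\lesssim|\theta|\Theta(1/|\theta|)$. As $e^{i\theta Z}u$ is a solution, stability gives, for small $\theta$,
\begin{equation}\label{hold}
\|w(\theta)\|_k\lesssim(|\theta|\gamma^k)^{1/4}.
\end{equation}

\emph{Step 2: higher derivatives.} Let $X\subset C([t_0,T_+);L^2)$ and $Y$ be the spaces with norms
\[
\|w\|_X=\sup_{k\ge0}\gamma^{-k/4}\|w\|_k,\qquad
\|(f,h)\|_Y=\sup_{k\ge0}\gamma^{-k/4}\big(\|f\|_{L^{4/3}(J_k)}+\|h\|_{L^\infty L^2(J_k)}\big).
\]
With $P=1_{\{|Z|\le K\}}$, define the cubic polynomial
\begin{equation}\label{Phi}
\Phi(w)=\big(\cH w-F(u+w)+F(u),\,Pw\big).
\end{equation}
It maps $X$ to $Y$ by \eqref{str}, and $\Phi_1w=(\Lambda w,Pw)$.

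Elements of $X$ tend to zero at $T_+$, so $\|w\|_k\lesssim\sum_{l\ge k}\|\cH w\|_{L^{4/3}(J_l)}$. Lemma \ref{cpt} therefore gives $\|w\|_X\le C\eps\|w\|_X+CK\|\Phi_1w\|_Y$. We fix $\eps$ small, so that $\Phi_1$ is bounded below.

By \eqref{hold}, $w(\theta)\to0$ in $X$. Also
\[
\Phi(w(\theta))=\Big(0,\sum_{n\ge1}\frac{(i\theta Z)^n}{n!}Pu\Big),
\]
and on $J_k$ we have $\|Z^nPu\|_2\le K^{n-1/2}\Theta(K)^{1/2}\lesssim K^n\gamma^{k/4}$. By Lemma \ref{taylor}, the Taylor coefficients of $w(\theta)$ satisfy $\|w_n\|_X\le C^n$. Applying the spectral projections of $Z$ onto bounded intervals identifies $w_n$ with $(iZ)^nu/n!$.
\end{proof}

\begin{proposition}\label{schw}
After a Galilean transformation, a spatial translation and possibly an exchange of $x$ and $y$, the sequence $a_k$ is contracting, $b_k$ is expanding, and on $J_k$
\begin{equation}\label{mom}
\|(x/a_k)^nu\|_2+\|(y/b_k)^nu\|_2+\|(a_kD_x)^nu\|_2+\|(b_kD_y)^nu\|_2\le(Cn)^n .
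\end{equation}
\end{proposition}

\begin{proof}
Galilean transformations and translations add arbitrary independent constants to $D_x$, $D_y$, $x-tD_y$ and $y-tD_x$. We use them below to make the limits $c$ of Lemma \ref{an} vanish.

Suppose first that both sequences expand. Then $T_-$ is finite and $T_+=\infty$. Measure time from $T_-$, so that $t_k\sim a_kb_k$. Lemma \ref{an} applies forward in time to $a_jD_x$ and $b_jD_y$. It applies backward in time to $(x-tD_y)/a_j$ and $(y-tD_x)/b_j$. Since $x$ commutes with $D_y$ and $y$ with $D_x$, we obtain \eqref{mom}, and $u$ is a Schwartz solution.

By \eqref{vir}, $I=\|xu\|_2^2$ satisfies $I''=2\|u_y\|_2^2\ge(I')^2/(2I)$, so $\sqrt I$ is convex. On $J_k$ we have $\sqrt I\lesssim a_k$. Hence $\sqrt I\to0$ as $t\to0$, and $\sqrt I/t\lesssim b_k^{-1}\to0$ as $t\to\infty$. This forces $I=0$, which is absurd. Time reversal excludes two contracting sequences.

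We may therefore assume that $a_k$ contracts and $b_k$ expands. Let
\[
\mathcal Z_j=\Big\{b_jD_y,\ \frac{x-(t-t_j)D_y}{a_j},\ a_jD_x,\ \frac{y-(t-t_{j+1})D_x}{b_j}\Big\}.
\]
For $k\ge j$ we have $(t_k-t_j)/b_k\lesssim\sum_{j\le l<k}a_lb_l/b_k\lesssim(k-j)\gamma^{k-j}a_j$, and there is a symmetric bound for $k\le j$. After increasing $\gamma$, this gives the following fact.
\begin{itemize}
\item[$(*)$] The first two members of $\mathcal Z_j$ for $k\ge j$, and the last two for $k\le j$, are linear combinations of the corresponding two members of $\mathcal Z_k$, with coefficients $O(\gamma^{|k-j|})$.
\end{itemize}
So Lemma \ref{an} applies to all four operators. Once $\lim_{k\to\infty}\eta_k=0$, the limit of $x_k-(t_k-t_j)\eta_k$ is independent of $j$, and one translation removes it. The other pair is treated in the same way. This proves \eqref{mom}.
\end{proof}

From now on we take each $g_k$ to be a scaling combined with a time translation. By \eqref{mom}, the time slices of $u$ on $J_k$ are bounded in the Schwartz space in the $k$-th coordinates, uniformly in $k$. Hence the compactness properties and Lemma \ref{cpt} remain valid. The operator $L$ and the quantity $|xy||u|^2$ are unchanged by these coordinates. In particular,
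\begin{equation}\label{ptw}
|xy||u|^2\lesssim1 .
\end{equation}

\begin{proposition}\label{boost}
There is $\theta_0\in(0,1)$ such that $\sup_t\|e^{\theta_0|L|}u(t)\|_2<\infty$.
\end{proposition}

\begin{proof}
We work on the whole lifespan, with the norms
\[
\|w\|_X=\sup_{k\in\Z}\sum_{Z\in\mathcal Z_k\cup\{1\}}\|Zw\|_k,\qquad
\|f\|_{Y_1}=\sup_{k\in\Z}\sum_{Z\in\mathcal Z_k\cup\{1\}}\|Zf\|_{L^{4/3}(J_k)},
\]
and $Y=Y_1\times L^\infty L^2$. Define $\Phi$ by \eqref{Phi} with $P=1_{\{|L|\le K'\}}$. Each $iZ$ with $Z\in\mathcal Z_k$ obeys the Leibniz rule on products $w_1\bar w_2w_3$, and $u\in X$. So $\Phi$ is a bounded cubic polynomial from $X$ to $Y$.

Let $w\in X$ and $Z\in\mathcal Z_j$. By $(*)$, $Zw$ tends to zero at one end of the lifespan. Integrating from that end gives
\[
\|Zw\|_j\lesssim\sup_k\sum_{Z'\in\mathcal Z_k}\|\cH Z'w\|_{L^{4/3}(J_k)}.
\]
Here $\cH Z'w=Z'\Lambda w+O(|u|^2|Z'w|+|u||Z'u||w|)$. Lemma \ref{cpt}, applied to the function $Z'w$ and the operator $Z'$, gives
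\[
\||u|^2Z'w\|_{L^{4/3}(J_k)}\le\eps\|Z'w\|_k+K^2\|w\|_{L^\infty L^2}.
\]
Also $\|w\|_k\lesssim\|w(t_k)\|_2+\|\Lambda w\|_{L^{4/3}(J_k)}$ by \eqref{str} and subdivision of $J_k$. For small $\eps$ we get
\[
\|w\|_X\lesssim\|\Lambda w\|_{Y_1}+\|w\|_{L^\infty L^2}.
\]
The set $\{f:\|\langle z\rangle f\|_2+\|\nabla f\|_2\le1\}$ is compact in $L^2$. Hence the norm of $1-P:X\to L^\infty L^2$ tends to zero as $K'\to\infty$. So $\Phi_1$ is bounded below for large $K'$.

The function $e^{i\theta L}u=u(t,e^\theta x,e^{-\theta}y)$ solves \eqref{null}, and the Schwartz bounds show that $w(\theta)=e^{i\theta L}u-u\to0$ in $X$. Moreover $\Phi(w(\theta))=(0,(e^{i\theta L}-1)Pu)$. Lemma \ref{taylor} now gives $\|L^nu(t)\|_2\le C^nn!$ for all $t$.
\end{proof}

\subsection{Decay away from the null lines}
The next argument uses convexity of weighted norms, in the spirit of \cite{EKPV}.

\begin{proposition}\label{xy}
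For $n\ge2$ we have $\|(xy)^nu(0)\|_2\le(Cn\log n)^n$.
\end{proposition}

\begin{proof}
We may assume $n\ge4$ and work in the quadrant $x,y>0$. The other quadrants are reached by reflections and conjugation, which can only change the sign of $\mu$. Put $\rho=xy/(x+y)$ in the quadrant and $\rho=0$ elsewhere. Then $|\nabla^j\rho|\lesssim_j\rho^{1-j}$ in the quadrant. Let
\[
I(t)=\|\rho^nu(t)\|_2^2,\qquad R(t)=I(t)^{1/(2n)}.
\]
We claim that, wherever $R>0$,
\begin{equation}\label{ode}
R''\ge-C_1^2n^2R^{-3},
\end{equation}
with $C_1$ independent of $n$.

Apply \eqref{vir} with $\Psi=\rho^{2n}$, and let $\mathcal Y=\rho_x\pa_y+\rho_y\pa_x$. Since $(\rho_{xx},\rho_{xy},\rho_{yy})=-2(x+y)^{-3}(y^2,-xy,x^2)$, the first three terms of $I''$ equal
\[
2n(2n-1)\|\rho^{n-1}\mathcal Yu\|_2^2-4n\int\rho^{2n-1}(x+y)^{-3}|Lu|^2 .
\]
Set $v=\rho^{n-1}u$, so that $\rho^{n-1}\mathcal Yu=\mathcal Yv-2(n-1)\rho_x\rho_y\rho^{-1}v$. Integrating the cross term by parts gives
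\[
\|\rho^{n-1}\mathcal Yu\|_2^2=\|\mathcal Yv\|_2^2+\int\big(4n^2\rho_x^2\rho_y^2+O(n)\big)\rho^{2n-4}|u|^2 .
\]
On the other hand, $\Psi_{xxyy}=(16n^4\rho_x^2\rho_y^2+O(n^3))\rho^{2n-4}$. So the terms of order $n^4$ cancel. By \eqref{ptw}, $|\Psi_{xy}||u|^4\lesssim n^2\rho^{2n-4}|u|^2$. Finally, $I'=2n\int\operatorname{Im}(\rho^n\bar u\,\mathcal Yv)$, so $(I')^2\le4n^2I\|\mathcal Yv\|_2^2$. Altogether,
\begin{equation}\label{conv}
I''-\Big(1-\frac1{2n}\Big)\frac{(I')^2}I\ge-Cn^3\|\rho^{n-2}u\|_2^2-Cn\|(xy)^{-1}\rho^nLu\|_2^2 .
\end{equation}
Since $\rho^{n-2}\le R^{n-2}+R^{-2}\rho^n$, we have $\|\rho^{n-2}u\|_2\lesssim R^{n-2}$.

For the last term, write $(x,y)=(re^s,re^{-s})$. Then $L=D_s$ and $\rho=r/(2\cosh s)$. Let $f=(2\cosh s)^{-n}u$ on the quadrant, so that $\|r^nf\|_2=R^n$. The factor $(2\cosh s)^{-n}$ is holomorphic and bounded by $1$ for $|\operatorname{Im}s|\le1$. By Proposition \ref{boost} and the Paley--Wiener theorem, $\|e^{\theta_0|L|}f\|_2\lesssim1$ uniformly in $n$.

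For $r,\lambda>0$ we have the elementary inequality
\[
r^{n-2}\lambda\lesssim nR^{-2}r^n+nR^{n-2}e^{\theta_0\lambda}.
\]
To see it, treat separately the cases where $\theta_0\lambda$ is smaller or larger than $n(1+\log_+(r/R))$. As $r$ commutes with $L$, it follows that $\|r^{n-2}Lf\|_2\lesssim nR^{n-2}$. Also $\|r^{n-2}f\|_2\lesssim R^{n-2}$, and $(xy)^{-1}\rho^n|Lu|\le r^{n-2}(|Lf|+n|f|)$. Hence the right side of \eqref{conv} is at least $-Cn^3R^{2n-4}$. The left side equals $2nR^{2n-1}R''$, so \eqref{ode} follows.

The same proof, with the same $C_1$, applies to every boost $e^{i\beta L}u$. Let $|\beta|\le1+\log n$, and let $R$ now refer to this boost. Since $\rho\le\min(x,y)$, \eqref{mom} gives $R(t_m)\lesssim n^2a_m$ and $R(t_{-m})\lesssim n^2b_{-m}$. So $R(t_{\pm m})\le1$ for some $m\sim\log n$.

The functions
\[
\bar R(t)=\big(1+2C_1n|t-t_{\pm m}|\big)^{1/2}
\]
satisfy \eqref{ode} with equality on $(t_{-m},t_m)$, and they dominate $R$ at both endpoints. At a positive interior maximum of $R-\bar R$ we would have $(R-\bar R)''>0$, which is impossible. Thus $R\le\bar R$, and \eqref{short} gives $R(0)^2\lesssim n\log n$.

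The region $n^{-2}\le x/y\le n^2$ is covered by $O(\log n)$ sectors, on each of which $xy\lesssim\rho(e^{-\beta}x,e^\beta y)^2$ for one such $\beta$. There we use the bound on $R(0)$ with exponent $2n$. In the remaining region $xy\le n^{-2}(x^2+y^2)$, and \eqref{mom} suffices.
\end{proof}

\subsection{Unique continuation}

\begin{proof}[Proof of Proposition \ref{plane}]
By the Schwartz bounds, the norm of $1_{\{x>A\}}u$ in $(L^\infty L^2\cap L^4)(J_k)$ is $O(a_k/A)$. Fix a large $A$ and translate the line $x=A$ to $x=0$. Let $\Pi=1_{\{x>0\}}$. Then $\|\Pi u\|_{L^4((0,T_+)\times\R^2)}$ is as small as we wish, and $\|\Pi u(t)\|_2\to0$ as $t\to T_+$. By \eqref{mom}, Proposition \ref{xy} still holds after the translation.

Define the pseudoconformal transform $w$ by
\[
u(t,x,y)=t^{-1}e^{ixy/t}\,w(-1/t,x/t,y/t),\qquad0<t<T_+ .
\]
Then $w$ solves \eqref{null} on $(-\infty,s_+)$, where $s_+=-1/T_+$. The transform commutes with $\Pi$ and preserves the $L^2_z$ and $L^4_{t,z}$ norms. Since $U(t)$ has kernel $(2\pi|t|)^{-1}e^{ixy/t}$, it takes $Uu(0)$ to $U\varphi$, where $\hat\varphi(\xi,\eta)=u(0,-\eta,-\xi)$. Therefore
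\begin{equation}\label{phi}
\lim_{s\to-\infty}\|w(s)-U(s)\varphi\|_2=0,\qquad\|(\pa_x\pa_y)^n\varphi\|_2\le(Cn\log(n+2))^n .
\end{equation}

Let $W=\Pi w$ for $s<s_+$ and $W=0$ for $s\ge s_+$. Let $P_\pm=1_{\{\pm D_y>0\}}$. After the Fourier transform in $y$, $U(s)$ is translation in $x$ by $s\eta$. Hence
\begin{equation}\label{side}
\Pi U(s)P_\mp=\Pi U(s)P_\mp\Pi\qquad\text{for }\pm s\ge0 .
\end{equation}
We write Duhamel's formula for $P_-w$ from $-\infty$, and for $P_+w$ from a time tending to $s_+$. Using \eqref{side} and $W(s_+-)=0$, we obtain
\begin{align*}
P_-W(s)&=\Pi U(s)P_-\varphi-i\Pi\int_{-\infty}^sU(s-s')P_-F(W(s'))\,ds',\\
P_+W(s)&=i\Pi\int_s^\infty U(s-s')P_+F(W(s'))\,ds'.
\end{align*}
Both identities remain true for $s\ge s_+$. For the first one, \eqref{side} shows that its right side is $\Pi U(s-s_+)$ applied to its value at $s_+$, and that value is zero. Adding them gives
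\[
W=W_0+\mathcal GF(W),\qquad W_0=\Pi UP_-\varphi,
\]
where $\mathcal G:L^{4/3}(\R^3)\to L^4(\R^3)$ is bounded and commutes with time translations.

Apply Lemma \ref{taylor} with $X=Y=L^4(\R^3)$ and $\Phi(h)=h-\mathcal G(F(W+h)-F(W))$. Since $W$ is small, $\Phi_1$ is invertible. The curve $h(\theta)=W(\cdot+\theta)-W$ tends to zero, and $\Phi(h(\theta))=W_0(\cdot+\theta)-W_0$. By \eqref{phi} we may take $B=C\log(n+2)$ at order $n$. Hence
\[
\|\pa_s^nW\|_{L^4(\R^3)}\le(Cn\log(n+2))^n .
\]
Since $\sum1/(n\log n)=\infty$, the Denjoy--Carleman theorem \cite[Theorem 19.11]{Ru} shows that $\theta\mapsto\langle W(\cdot+\theta),\phi\rangle$ is quasi-analytic for each $\phi\in C_c^\infty(\R^3)$. It vanishes for large $\theta$, so $W=0$.

Thus $u(0)$ vanishes on a half-plane. By \eqref{mom}, $u(0)$ is a real-analytic function of $x$ with values in $L^2_y$. Therefore $u=0$, a contradiction.
\end{proof}

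\section{Estimates on the cylinder}\label{s4}

Write frequencies as $k=(k_1,k_2)=(k_h+k_v,k_h-k_v)$. Then $\Gamma=\{k_v\in\Z\}$, with Lebesgue measure in $k_h$ and counting measure in $k_v$. For a free solution $u=Uf$ on $\cC$ and a product $R$ of dyadic intervals, let $u_R$ be the Fourier restriction of $u$ to $R$. Put
\[
m_R=\|u_R(0)\|_2,\qquad s_R(I)=|R|^{-1/2}\|u_R\|_{L^\infty(I\times\cC)}.
\]
We first note that
\begin{equation}\label{cube}
\sum_{|R|\ge1}s_R(I)^3\lesssim\|f\|_2^3 .
\end{equation}
Indeed, by symmetry it suffices to sum over rectangles whose first side is at least $1$. Define $h(\xi+\theta,\eta)=|\hat f(\xi,\eta)|$ for $(\xi,\eta)\in\Gamma$ and $0\le\theta<2$. Then $\|h\|_2\sim\|f\|_2$ and $\|u_R\|_\infty\lesssim\int_{R+[0,2]\times\{0\}}h$, so \eqref{Xp} applies.

\subsection{An inverse Strichartz inequality}
Call $(R,R')$ a \emph{transverse pair} if both rectangles have dimensions comparable to some $N_1\times N_2$ and, for all $k\in R$ and $k'\in R'$,
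\[
|k_1-k_1'|\sim N_1,\qquad|k_2-k_2'|\sim N_2,\qquad|k_h-k_h'|\sim N_1+N_2 .
\]
The constants in the next lemma depend on those implicit in its hypotheses.

\begin{lemma}\label{bil}
Let $(R,R')$ be a transverse pair with $|R|\gtrsim1/\tau$. If $|I|=\tau$ and $\tau$ is sufficiently small, then
\[
\int_{I\times\cC}|u_Ru_{R'}|^2\lesssim\big(s_R(I)s_{R'}(I)\big)^{1/8}(m_Rm_{R'})^{15/8}+\tau^{1/32}(m_Rm_{R'})^2 .
\]
\end{lemma}

\begin{proof}
Make a Galilean transformation with frequency in $R\cap\Gamma$, and rescale the rectangles to unit size. After normalization we obtain free solutions $v,w$ with mass one and bounded frequencies. They live on a cylinder with period $(\pi N_1,-\pi N_2)$, of length $\ell\gtrsim\tau^{-1/2}$. The time interval has length $T=\tau N_1N_2\le\tau\ell^2$.

Let $\sigma$ be the coordinate normal to the period. The original frequency $k$ now has $\sigma$-velocity $2k_h/(N_1^2+N_2^2)^{1/2}$, up to an additive constant. So the $\sigma$-velocities of $v$ and $w$ differ by $\gtrsim1$. Let $\varrho_v(t,\sigma)$ be the integral of $|v|^2$ over the circle. Then
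\begin{equation}\label{1d}
\sup_{d\in\R^2}\int_{\R^2}\varrho_v(t,\sigma)\,\varrho_w((t,\sigma)+d)\,dt\,d\sigma\lesssim1 .
\end{equation}
To see this, expand $v$ and $w$ in Fourier series along the circle. For each pair of modes, the map from the two $\sigma$-frequencies to the total $(t,\sigma)$-frequency is injective with Jacobian $\gtrsim1$. Plancherel's theorem bounds the $L^2_{t,\sigma}$ norm of the product by the product of the $L^2_\sigma$ norms. Summing the squares gives \eqref{1d}.

Divide the spacetime region into cells $Q$, each the product of the circle with an $\ell\times\ell$ square in $(t,\sigma)$, truncated to the time interval. Lift each cell to a cube in $\R^3$. Let $\psi_Q$ be a Schwartz function adapted to this cube, with $\psi_Q\ge1$ on it and Fourier support in a ball of radius $O(1/\ell)$. Define $e_v(Q)=\ell^{-1}\|\psi_Qv\|_{L^2(\R^3)}^2$. Mass conservation and \eqref{1d} give
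\begin{equation}\label{cells}
\sum_Qe_v(Q)\lesssim1+\frac T\ell,\qquad\sum_Qe_v(Q)e_w(Q)\lesssim\ell^{-2}\int_{\R^2}\langle d/\ell\rangle^{-10}\,\mathrm dd\lesssim1 .
\end{equation}

The spacetime Fourier transform of $\psi_Qv$ is supported within $O(1/\ell)$ of the characteristic surface. So $\psi_Qv=\int_{|\lambda|\lesssim1/\ell}e^{i\lambda t}Uf_\lambda\,d\lambda$ on the plane, with $\int\|f_\lambda\|_2\,d\lambda\lesssim e_v(Q)^{1/2}$. Bernstein's inequality and \eqref{LV} yield
\[
\sup_Q|v|^2\lesssim e_v(Q),\qquad\|vw\|_{L^{7/4}(Q)}\lesssim\big(e_v(Q)e_w(Q)\big)^{1/2}.
\]
By H\"older's inequality and \eqref{cells},
\begin{equation}\label{hol}
\int|vw|^2\lesssim\sum_Q\sup_Q|vw|^{1/4}\big(e_v(Q)e_w(Q)\big)^{7/8}\lesssim\Big(\sum_Q\sup_Q|v|^4\Big)^{1/16}\Big(\sum_Q\sup_Q|w|^4\Big)^{1/16}.
\end{equation}

We estimate these sums by orthogonality on sparse sets, as in $\eps$-removal arguments \cite{Tao}. Choose in each closed cell a point $P_Q$ where $|v|$ is largest. Split the points into four families, each $\ell$-separated in $(t,\sigma)$. Evaluation at $P_Q$, composed with a smooth frequency cutoff, is a linear functional of $v(0)$. By \eqref{per}, the Gram matrix of these functionals within one family has diagonal entries $O(1)$ and other entries $O(1/\ell)$. Hence $\sum|v(P_Q)|^2\lesssim1$ over any set of at most $\ell$ points.

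It follows that the $\lfloor\ell\rfloor$ largest values contribute $O(\|v\|_\infty^2)$ to $\sum|v(P_Q)|^4$, where the supremum is over our time interval. All other values satisfy $|v(P_Q)|^2\lesssim1/\ell$. Using \eqref{cells} for them, we get
\[
\sum_Q\sup_Q|v|^4\lesssim\|v\|_\infty^2+\ell^{-1}(1+T/\ell)\lesssim\|v\|_\infty^2+\tau^{1/2}.
\]
The same holds for $w$, and $\|v\|_\infty+\|w\|_\infty\lesssim1$. Insert these bounds in \eqref{hol} and undo the scaling.
\end{proof}

\begin{proposition}\label{inv}
For each $\eps>0$ there is $\delta>0$ with the following property. If $\tau\le\delta$, $\|f\|_2\le1$ and $\|Uf\|_{L^4([0,\tau]\times\cC)}\ge\eps$, then some dyadic rectangle $R$ satisfies
\[
|R|\ge\delta/\tau,\qquad s_R([-\tau/\delta,\tau/\delta])\ge\delta .
\]
\end{proposition}

\begin{proof}
By approximation we may assume that $\hat f$ is bounded with compact support. Take a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Put $B(p,q)=p_1q_2+p_2q_1=2(p_hq_h-p_vq_v)$. Then $\int\chi(t/\tau)|u|^4$ is a constant multiple of
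\begin{equation}\label{quad}
\int_{\Gamma^3}\tau\hat\chi(\tau B(p,q))\,\hat f(k)\overline{\hat f(k+p)\hat f(k+q)}\hat f(k+p+q)\,dk\,dp\,dq .
\end{equation}
Only $|B|\le1/\tau$ contributes. Fix a small $\lambda>0$.

\emph{Step 1: degenerate interactions.} In this step we take absolute values inside \eqref{quad}.

On $\{q_v=0\}$ we have $B=2p_hq_h$. Cauchy--Schwarz in $k_v$ and $k_v+p_v$ reduces the integral to its one-dimensional version for the function $\|\hat f(k_h,\cdot)\|_{\ell^2}$. The smaller of $|p_h|,|q_h|$ is at most $\tau^{-1/2}$, so this part is $O(\tau^{1/2})$. The same holds for $\{p_v=0\}$, and we discard both sets.

The integral in $k$ is at most $\int|\hat f(k)\hat f(k+p)|^2dk$, whose integral in $p$ is $O(1)$. So a set of pairs $(p,q)$ contributes at most $C\tau$ times the largest measure of its sections at fixed $p$. The same is true with $p$ and $q$ exchanged. If $S$ is convex and symmetric about the origin, the length of $S\cap\{q_v=j\}$ is nonincreasing in $|j|$. Hence the measure of $S\cap\Gamma\setminus\{q_v=0\}$ is at most the area of $S$.

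Consequently, each of the following cases contributes $O(\lambda)$.
\begin{enumerate}
\item[(i)] $|q_i|\le\lambda|p_i|$ or $|p_i|\le\lambda|q_i|$ for some $i\in\{1,2\}$. With $p$ or $q$ fixed, respectively, the section lies in a symmetric parallelogram of area $4\lambda/\tau$.
\item[(ii)] Case (i) fails and $|p_1p_2|\le\lambda^3/\tau$. Then $q$ lies in the rectangle $|q_i|\le|p_i|/\lambda$, of area at most $4\lambda/\tau$.
\item[(iii)] Case (i) fails and $|p_h|,|q_h|\le\lambda^3|p|$. Then $|p||q|\lesssim|B|$. So $q$ lies in the rectangle $|q_h|\le\lambda^3|p|$, $|q_v|\lesssim1/(\tau|p|)$, of area $O(\lambda^3/\tau)$.
\end{enumerate}
Call the remaining triples $(k,p,q)$ \emph{good}.

\emph{Step 2: the remaining interactions.} Use the dyadic Whitney decomposition of $\R^2$ off the diagonal in each of the two frequency coordinates. It assigns to almost every pair $(k,k')$ a unique pair of dyadic rectangles with sides comparable to $|k_i-k_i'|$. Subdivide their sides by a fixed dyadic factor comparable to $\lambda^4$. Doing this for $(k,k+p)$ and for $(k+q,k+p+q)$ splits \eqref{quad} into terms
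\begin{equation}\label{term}
\int\chi(t/\tau)\,u_{R_1}\overline{u_{R_2}u_{R_3}}u_{R_4}.
\end{equation}
The terms containing no good triple are covered by Step 1.

In any other term, the four rectangles have comparable dimensions and area $\gtrsim_\lambda1/\tau$, and they lie within $O_\lambda(1)$ side lengths of each other. So each rectangle occurs in $O_\lambda(1)$ such terms. If the good triple has $|p_h|>\lambda^3|p|$, then $(R_1,R_2)$ and $(R_3,R_4)$ are transverse pairs, with constants depending on $\lambda$. Otherwise $|q_h|>\lambda^3|p|$, and $(R_1,R_3)$ and $(R_2,R_4)$ are transverse. We apply Cauchy--Schwarz to \eqref{term} accordingly, and then Lemma \ref{bil} on each interval $I_j=[j\tau,(j+1)\tau]$.

A point $(k,k')$ belongs to $O_\lambda(1)$ transverse pairs, so $\sum(m_Rm_{R'})^2\lesssim_\lambda1$. By H\"older's inequality and \eqref{cube},
\[
\sum_{(R,R')}(s_Rs_{R'})^{1/8}(m_Rm_{R'})^{15/8}\lesssim_\lambda\Big(\sum_Rs_R^4\Big)^{1/16}\lesssim\sup_Rs_R^{1/16}.
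\]
For $\tau$ small in terms of $\lambda$, we conclude that
\[
\eps^4\le C\lambda+C_\lambda\tau^{1/32}+C_\lambda\sum_{j\in\Z}\langle j\rangle^{-2}\sup_{|R|\gtrsim_\lambda1/\tau}s_R(I_j)^{1/16}.
\]
Choose $\lambda$ small, and then $\tau$ small. Since $s_R\lesssim1$, the terms with $|j|$ large are negligible. Hence $s_R(I_j)\gtrsim_\eps1$ for some such $R$ and some $|j|\lesssim_\eps1$.
\end{proof}

\subsection{Profiles}
Given a frame and $\varphi\in L^2(\R^2)$, let $\mathcal E_n\varphi$ be the free solution on $\cC$ that equals $g_n^\sharp U\varphi$ at time $t_n$.

\begin{lemma}\label{trans}
Let $I_n\ni0$ be intervals with $|I_n|\to0$. Then $\|\mathcal E_n\varphi-g_n^\sharp U\varphi\|_{L^4(I_n\times\cC)}\to0$, and Proposition \ref{prof}(3) holds on $I_n\times\cC$.
\end{lemma}

\begin{proof}
By \eqref{str}, all the expressions are bounded linear functions of $\varphi$ or $h$, uniformly in $n$. So we may assume that the spatial Fourier transforms of $\varphi$ and $h$ are smooth and compactly supported in all variables. With an error $o(1)$, we may replace $s_*$ by $-t_n/(a_nb_n)$, and omit the cutoff $1_{\{|z|<\ell_n/2\}}$ from the data and the source.

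Let $v$ be the resulting solution on the plane. After applying $g_n^{-1}$, the solution on the cylinder is the periodization $v_n=\sum_jv(s,z+j\omega_n)$. The time interval lies in $[-T_n,T_n]$, where $T_n=(|I_n|+|t_n|)/(a_nb_n)=o(\ell_n^2)$. The mass of $v_n$ is bounded, and $v$ satisfies \eqref{per}. Therefore
\[
\int_{S<|s|<T_n}\int|v_n|^4\lesssim\int_{S<|s|<T_n}\big(\langle s\rangle^{-2}+\ell_n^{-2}\big)ds\lesssim S^{-1}+o(1).
\]
The $L^4$ norm of $v$ on $|s|>S$ also tends to zero as $S\to\infty$. On $|s|\le S$, the periodization of $1_{\{|z|\ge\ell_n/2\}}v$ tends to zero in $L^4$, by rapid decay.
\end{proof}

Call two frames \emph{orthogonal} if no subsequence of $g_n^{-1}g_n'$ stays in a compact subset of the group, even when the spatial centers of $g_n'$ are shifted by elements of $\Z\omega$.

\begin{lemma}\label{orth}
For orthogonal frames and $v,v'\in L^4(\R^3)$, we have $\|g_n^\sharp v\cdot(g_n')^\sharp v'\|_{L^2(\R\times\cC)}\to0$.
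\end{lemma}

\begin{proof}
By density, it suffices to take for $v$ and $v'$ the indicator function of a fixed cube. We drop the index $n$. The supports $S,S'$ of the transplanted functions have measures comparable to $(ab)^2$ and $(a'b')^2$, and the squared norm is $|S\cap S'|/(aba'b')$. Suppose that it is $\gtrsim1$ along a subsequence. Then $ab\sim a'b'$ and $|S\cap S'|\sim|S|\sim|S'|$.

At some time, therefore, $S'$ covers a fixed proportion of a segment of length $\sim b$ parallel to the $y$-axis. That time slice of $S'$ consists of the $\Z\omega$-translates of a rectangle of size $\sim a'\times b'$. At most $O(1+a')$ of them meet the segment, so $b\lesssim b'+a'b'$. If $b'/b\to0$, this forces $b,b'\to0$. But then at most one translate meets the segment, and $b\lesssim b'$ after all. By symmetry $b\sim b'$, and hence $a\sim a'$.

Now apply $g_n^{-1}$. Then $S$ is a fixed cube. The set $S'$ is a box of comparable size that moves with some velocity $c_n$ for a bounded time, on a cylinder of circumference $\ell_n$. The two overlap for a time $O(|c_n|^{-1}+\ell_n^{-1})$. So $c_n$ is bounded. Since the sets meet, their centers are then at bounded distance modulo the period. This contradicts orthogonality.
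\end{proof}

\begin{proof}[Proof of Proposition \ref{prof}]
If $u_n$ are free solutions on $\cC$ with bounded mass, then $g_n^{-1}u_n$ has bounded mass on every disc of radius $\ell_n/2$. Along a subsequence it converges weakly in $L^2_{\rm loc}$, at each time, to $U\varphi$ for some $\varphi\in L^2(\R^2)$. Lemmas \ref{trans} and \ref{orth} show that
\begin{equation}\label{weak}
g_n^{-1}\mathcal E_n\varphi\rightharpoonup U\varphi,\qquad(g_n')^{-1}\mathcal E_n\varphi\rightharpoonup0\quad\text{if }g_n'\text{ is orthogonal to }g_n .
\end{equation}

Set $u_n^0=Uf_n$. Suppose that $u_n^{J-1}$ has been defined and that $(g_n^j)^{-1}u_n^{J-1}\rightharpoonup0$ for $j<J$. Passing to a subsequence, let $\eps_J=\lim_n\|u_n^{J-1}\|_{L^4([0,\tau_n]\times\cC)}$. If $\eps_J=0$, we stop.

Otherwise Proposition \ref{inv} gives rectangles $R_n$ with $|R_n|\to\infty$, and points $(t_n,z_n)$ with $t_n\to0$, at which
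\[
|(u_n^{J-1})_{R_n}|\gtrsim_{\eps_J,M}|R_n|^{1/2}.
\]
Let $g_n^J$ be centered at this point, with frequency in $R_n\cap\Gamma$ and with $1/a_n,1/b_n$ equal to the sides of $R_n$. Along a subsequence this is a frame, the rescaled $R_n$ converge to a unit square $R_*$, and $(g_n^J)^{-1}u_n^{J-1}\rightharpoonup U\varphi^J$.

The rescaled frequencies lie on parallel lines with spacing $2\pi/\ell_n$. In the Plancherel measure, a $\theta$-neighborhood of $\pa R_*$ therefore has measure $O(\theta+\ell_n^{-1})$. By Cauchy--Schwarz, the lower bound persists when the sharp frequency cutoff is replaced by a fixed smooth one. Letting $n\to\infty$ gives $\|\varphi^J\|_2\gtrsim_{\eps_J,M}1$. Since this weak limit is nonzero, $g_n^J$ is orthogonal to the earlier frames.

Put $u_n^J=u_n^{J-1}-\mathcal E_n^J\varphi^J$. By \eqref{weak}, the inductive hypothesis persists. Computing the masses at time $t_n$ gives
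\[
\|u_n^J\|_2^2=\|u_n^{J-1}\|_2^2-\|\varphi^J\|_2^2+o(1).
\]
Hence $\sum\|\varphi^j\|_2^2\le M$, and so $\eps_J\to0$. Take a diagonal subsequence. Lemma \ref{trans} gives $r_n^J=u_n^J+o(1)$ in $L^4$, which proves (1). Assertions (2) and (3) are Lemmas \ref{orth} and \ref{trans}.
\end{proof}

\end{document}
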